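# The Fluctuations of Drifted Internal Diffusion Limited Aggregation are of Order $\sqrt{\log n}$

Claude

*Autonomous unpublished manuscript*

**Abstract:** We consider the iDLA cluster of any random walk on $\mathbb Z^d$, $d\ge2$, with bounded steps and non-zero drift. The Hausdorff distance between the normalised cluster and the true heat ball of Lucas is almost surely of exact order $n^{-1/(d+1)}\sqrt{\log n}$. The inner and outer errors each have this order. We also prove that the true heat ball is convex.

**Keywords:** Internal Diffusion Limited Aggregation, Fluctuations, Parabolic Obstacle Problem, Heat Ball.

## 1 Introduction

Internal Diffusion Limited Aggregation (iDLA), in the form given by Diaconis and Fulton [5], grows a set by releasing walkers one by one from the origin. Each settles on the first vacant site it meets. For simple random walk, Lawler, Bramson and Griffeath [11] showed that the cluster is asymptotically a ball, and Lawler [10] gave a polynomial bound on the error. Asselah and Gaudillière [1, 2] and Jerison, Levine and Sheffield [8, 9] reduced this bound to $\log n$ in the plane and $\sqrt{\log n}$ in higher dimensions. Errors of order $\sqrt{\log n}$ occur infinitely often [3].

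Much less is known when the walk has a drift. Blachère [4] treated dimension one and conjectured that a limiting shape exists in every dimension. Lucas [14], adapting the method of Levine and Peres [13], proved convergence for two families of nearest-neighbour walks drifting along a coordinate axis. His limit is a bounded set with an unweighted mean value property for caloric functions, which he calls a true heat ball. His theorem gives no rate, and we know of no later improvement.

In this paper we find the exact rate, for every finitely supported law and every direction of drift. Let $d\ge2$, and let the step $\xi$ have non-zero mean and a finite support that generates $\mathbb Z^d$ as a group. Put
$$k=d-1,\qquad Q=d+1,\qquad R=n^{1/Q}.$$
After a linear map of determinant $\pm1$, we write points as $y=(x,t)\in\mathbb R^k\times\mathbb R$, and $\xi=(\xi_x,\xi_t)$ satisfies, for some $\alpha>0$,
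$$\mathbb E\xi_x=0,\qquad \mathbb E\xi_t=\alpha,\qquad \mathbb E\,\xi_x\xi_x^{\mathsf T}=\alpha I,\qquad \mathbb E\,\xi_x\xi_t=0 .$$
(Project along the mean to get $x$, take $\xi_t$ orthogonal to $\xi_x$ in $L^2$, and rescale.) Let $\mathbb L$ be the image of $\mathbb Z^d$ and $A(n)\subset\mathbb L$ the cluster of $n$ walkers. Normalise by $\phi_n(x,t)=(x/R,t/R^2)$.

**Theorem 1.1.** *There is an open set $D$, depending only on $d$, with the following properties.*

1. *Define the inner and outer errors, for the Euclidean distance, by*
$$\delta_I(n)=\max_{y\in\mathbb L\setminus A(n)}\operatorname{dist}(\phi_n(y),D^c),\qquad \delta_O(n)=\max_{y\in A(n)}\operatorname{dist}(\phi_n(y),D).$$
*There are deterministic constants $0<c<C$ such that almost surely, for all large $n$,*
$$c\,\frac{\sqrt{\log n}}{n^{1/(d+1)}}\le\delta_I(n),\ \delta_O(n)\le C\,\frac{\sqrt{\log n}}{n^{1/(d+1)}}.$$
*The same bounds hold for the Hausdorff distance between $\phi_n(A(n))$ and $D$.*
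2. *$|D|=1$, and $\int_D\phi=\phi(0)$ for every smooth $\phi$ with $\frac12\Delta\phi+\partial_t\phi=0$.*
3. *$D=\{0<t<T,\ |x|^2<b(t)\}$, where $T<\infty$ and $b$ is bounded and concave. In particular, $D$ is convex.*

The set $D$ is that of Lucas in our coordinates; the second point and the boundedness of $D$ are his. The first point settles Blachère's conjecture for bounded steps, with the optimal rate. The third point is the geometric input for that rate.

We first study $D$, proving convexity by intersection comparison, a classical method for parabolic equations (see [7]). We then show that the potential of the cluster nearly solves the obstacle problem defining $D$, first globally and then near the boundary. Three ideas are adapted from the symmetric case: testing the cluster against harmonic functions and controlling the error by their $\ell^2$ norm [1, 2, 8, 9], excluding thin tentacles [8, 2], and producing defects with a last batch of walkers [3].

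## 2 Heuristics

At distance $\lambda$ inside the boundary, a site should be visited about $\lambda^2$ times. It should then be vacant with probability $e^{-c\lambda^2}$, which suggests the scale $\lambda=\sqrt{\log n}$.

The number of visits differs from the potential of the cluster by a martingale, whose variance is governed by the squared $\ell^2$ norm of the Green function. For $d=2$ this is of order $R$, which is far too large. Killing the walk outside a convex set makes it small enough, and this is why we need convexity. Nothing in this section is used in the proofs.

## 3 The true heat ball

### 3.1 Definitions and notations

Constants $c,C$ depend only on the law of $\xi$. Distances and balls $B(y,\lambda)$ refer to $\|(x,t)\|=|x|+|t|^{1/2}$ unless called Euclidean. We put $L(r,t)=3+\log^+(r^2/t)$.

Let $\mathfrak K=\frac12\Delta-\partial_t$. Let $\Phi(x,t)=(2\pi t)^{-k/2}e^{-|x|^2/2t}$ for $t>0$, and $\Phi=0$ for $t\le0$. The operator $\mathfrak K$ generates the process $\mathfrak Z_j=(x+W_j,t-j)$, where $W$ is a Brownian motion. Its discrete counterpart is the *backward walk* $Z$, which jumps by $-\xi$ at rate $1/\alpha$ and has generator
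$$\mathcal Kf(y)=\alpha^{-1}\mathbb E[f(y-\xi)-f(y)].$$

For $r,t>0$, taking the supremum over stopping times, define
$$u_r(y)=\sup_{\theta\le t}\Big\{r^Q\big(\Phi(y)-\mathbb E_y\Phi(\mathfrak Z_\theta)\big)-\mathbb E_y\theta\Big\},\qquad D_r=\{u_r>0\}.$$
Set $u_r=0$ if $r\le0$ or $t\le0$, and write $u=u_1$, $D=D_1$.

We use the following standard facts on the parabolic obstacle problem [6, Chapter 1]. The function $v_r=r^Q\Phi-u_r$ is locally in $W^{2,1}_p$ on $\{t>0\}$ for all $p<\infty$, the exit time from $D_r$ is optimal, and
$$0\le v_r=\Phi*\mathbf 1_{D_r}\le t,\qquad \mathfrak Ku_r=\mathbf 1_{D_r}-r^Q\delta_0. \tag{3.1}$$
The singularity of $\Phi$ is harmless, since starting the problem at time $\epsilon$ changes $v_r$ by at most $\epsilon$.

By its definition, $u_r(x,t)=r^2u(x/r,t/r^2)$ is radial in $x$, and is convex and nondecreasing in $r$. We write $u_r'$ for its derivative in $|x|$. Put $\rho(y)=\inf\{r:y\in D_r\}$, so that $D_r=\{\rho<r\}$. Let $\mathcal T_r(y)\le t$ be the expected exit time of $\mathfrak Z$ from $D_r$, and let $g_r=u_r+\mathcal T_r$. Differentiating the supremum and the scaling relation in $r$ gives, in $D_r$,
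$$Qg_r=r\partial_ru_r=2u_r-x\cdot\nabla u_r-2t\partial_tu_r. \tag{3.2}$$
By convexity, $u_r\le(r-\rho)\partial_ru_r$. Hence
$$g_r\le2\mathcal T_r\quad\text{when } r-\rho\le r/2Q. \tag{3.3}$$

**Lemma 3.1.** *Let $y=(x,t)\in D_r$ and $L=L(r,t)$.*

(i) *If $\ell^2<t$, then $u_r\ge\ell^2/d$ somewhere in $\{|x'-x|\le\ell,\ t-\ell^2\le t'\le t\}$.*

(ii) *$t\le Cr^2$ and $|x|^2\le CtL$.*

(iii) *$0\le-u_r'/|x|\le g_r/t$, $\ |\partial_tu_r|\le CLg_r/t$ and $|\nabla^2u_r|\le C+CLg_r/t$.*

*Proof.* For (i), apply the maximum principle to $u_r(x',t')-(|x'-x|^2+t-t')/d$, which is caloric in $D_r$.

For (ii), take $q=|x|^2/t$ and $\ell^2=t/(2+q)$. On the cylinder, $u_r\le r^Q\Phi\le Cr^Q\Phi(y)$. Thus $(r^2/t)^{Q/2}(2+q)e^{-q/2}\ge c$, which gives both bounds.

For (iii), consider $f=-(t\partial_1u_r+x_1u_r)=t\partial_1v_r+x_1v_r$. It vanishes outside $D_r$, on $\{x_1=0\}$ and at $t=0$, and $\mathfrak Kf=-x_1$ in $D_r$. Doob's transform gives $f=x_1\mathbb E^*\tau$ for $x_1>0$. Here $\tau$ is the exit time from $D_r$, and under $\mathbb P^*$ the first coordinate is a 3-dimensional Bessel process.

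In particular $u_r'\le0$, so the time slices of $D_r$ are centred balls. Under $\mathbb P^*$ the modulus is a Bessel process of dimension $k+2$, which dominates that of dimension $k$. Hence $\mathbb E^*\tau\le\mathcal T_r$, proving the first bound. The others follow from (3.2) and $u_r''=2+2\partial_tu_r-(k-1)u_r'/|x|$. ∎

Since $u$ has compact support, testing (3.1) against $\phi$ proves point 2 of Theorem 1.1.

### 3.2 Convexity

Write $D=\{|x|^2<b(t)\}$. As $D_r$ increases with $r$, the ratio $b(t)/t$ is nonincreasing, so $\{b>0\}$ is an interval $(0,T)$. Since $\{\Phi>t\}\subset D$, Lemma 3.1 gives
$$t\log(1/t)\le b(t)\le Ct\log(1/t)\quad\text{for small }t. \tag{3.4}$$

**Theorem 3.2.** *The function $b$ is concave on $(0,T)$.*

*Proof.* Suppose not. Multiplying a chord by a factor slightly less than 1, we find $t_1<t_2<t_3$ and an affine function $l$, of slope $\kappa$, with $l<b$ at $t_1$ and $t_3$, and $l>b$ at $t_2$. Since $b(t)/t$ is nonincreasing, $l>0$ on $(0,t_3]$.

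Let $P(x,t)=l(t)f(|x|/\sqrt{l(t)})$, where $f=0$ on $[1,\infty)$ and
$$f'(\zeta)=-2\zeta\int_\zeta^1\eta^{-k-1}e^{\kappa(1-\eta^2)/2}\,d\eta\qquad(0<\zeta\le1).$$
Then $\frac12f''+\frac{k-1}{2\zeta}f'+\frac\kappa2\zeta f'-\kappa f=1$ on $(0,1]$: this holds at $1$, and the left side has derivative zero. So $\mathfrak KP=\mathbf 1_{P>0}$ off the axis $x=0$. On the axis, $P$ has a concave kink if $k=1$ and equals $+\infty$ if $k\ge2$. Also $P\le C|x|^{1-k}$.

Consequently $w=u-P$ is subcaloric where it is positive, and supercaloric where it is negative and $x\ne0$. We work in the half-strip of pairs $(|x|,t)$ with $\epsilon\le t\le t_3$.

For $i=1,3$, we have $w>0$ at $(\sqrt{l(t_i)},t_i)$. By the maximum principle, a path $\gamma_i$ in $\{w>0,\ t\le t_i\}$ joins this point to the level $t=\epsilon$. It arrives there with $|x|^2<b(\epsilon)$. Let $\mathcal C$ be the component of $\{w<0,\ t\le t_2\}$ containing $y_2=(\sqrt{b(t_2)},t_2)$.

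First, $\mathcal C$ avoids the axis. Otherwise a path from the axis to $y_2$, continued by the outward ray on which $u=0$, would cross $\gamma_3$. Second, $\mathcal C$ meets the level $\epsilon$ only where $|x|^2<b(\epsilon)$. Indeed $\gamma_1$, continued by the outward ray on which $P=0$, separates the rest of that level from $y_2$.

Thus $-w\mathbf 1_{\mathcal C}$ is bounded and subcaloric on $\mathbb R^k\times(\epsilon,t_2]$, and
$$0<P(y_2)\le C(t_2-\epsilon)^{-k/2}\int_{|x|^2<b(\epsilon)}|x|^{1-k}dx .$$
The right side tends to $0$ with $\epsilon$, a contradiction. ∎

This proves point 3. It also shows that $\rho^2=N(|x|^2,t)$, where $N$ is the Minkowski functional of the convex set $\{0<t<T,\ 0\le p<b(t)\}$. The function $N$ is sublinear and nondecreasing in $p$, and $N(0,t)=t/T$. Therefore
$$\rho^2\text{ is convex on }\{t>0\},\qquad \rho^2(x,t+a)\le\rho^2(x,t)+a/T\quad(a>0). \tag{3.5}$$

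### 3.3 Estimates near the boundary

For $y=(x,t)\in D_r$, write
$$s=r-\rho(y),\qquad \lambda=\operatorname{dist}(y,D_r^c),\qquad \psi=r^2-\rho^2,\qquad L=L(r,t).$$

**Lemma 3.3.** (i) *On $B(y,c\sqrt t/L)$, the functions $\log\rho$ and $\log(u_r+t)$ are Lipschitz with constant $CL/\sqrt t$. This also holds for $y\in\partial D_r$ with $t>0$. Hence $\lambda\ge cs\sqrt t/(Lr)$.*

(ii) *If $\|w\|<\lambda$, then $|\psi(y+w)-\psi(y)|\le\psi(y)\|w\|/\lambda$. Hence increasing $r$ by at most $s$ multiplies $\lambda$ by at most $C$.*

(iii) *$\lambda^2\le Crs$. If $s\le r/L$, then $\lambda^2\le Cts/r$ and $u_r(y)\ge c\lambda^2$.*

*Proof.* (i) Fix $t$ and increase $|x|$ and $r$, keeping $r^Qe^{-|x|^2/2t}$ constant. By (3.2) and Lemma 3.1(iii), $u_r$ does not decrease while it is positive. So $|\nabla\log\rho|\le|x|/(Qt)$. Homogeneity gives $x\cdot\nabla\log\rho+2t\partial_t\log\rho=1$, which bounds the time derivative. The claim for $u_r+t$ follows from Lemma 3.1 and $g_r\le u_r+t$.

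(ii) For $\|w\|/\lambda<\epsilon<1$, the points $y\pm w/\epsilon$ lie in $D_r$. Now use the concavity of $\psi$. For the consequence, apply the inequality to the larger radius, with $y+w$ a nearest point of $D_r^c$.

(iii) The point $(rx/\rho,r^2t/\rho^2)$ lies on $\partial D_r$. With Lemma 3.1(ii), this gives both upper bounds.

For the lower bound, let $\ell=\epsilon\lambda$ and $r'=r(1-\ell^2/t)^{1/2}$. Move $y$ radially outwards by $2\ell$. For a small constant $\epsilon$, the new point lies in $D_{r'}$, by (ii) and $r^2-r'^2\le C\epsilon^2rs$. Lemma 3.1(i) provides $(x'',t'')$ with $|x''|\ge|x|$, $t-\ell^2\le t''\le t$ and $u_{r'}(x'',t'')\ge\ell^2/d$. With $\kappa^2=t''/t$, scaling and monotonicity give
$$u_r(x,t)=\kappa^{-2}u_{\kappa r}(\kappa x,t'')\ge u_{r'}(x'',t'').\qquad∎$$

**Lemma 3.4.** *Suppose $\lambda<\sqrt t$. Let $\tau$ be the exit time from $D_r$ of $\mathfrak Z$ or, if $\lambda\ge1$, of $Z$. Then*
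$$\mathbb P_y(\tau>j)\le C\Big(\frac\lambda{\sqrt j}+\frac{\lambda^2}{rs}\Big).$$
*In particular, $\mathcal T_r(y)\le C(\lambda\sqrt t+t\lambda^2/(rs))$.*

*Proof.* Let $y'$ be a nearest point of $D_r^c$ and $(p,q)$ a subgradient of $\rho^2$ at $y'$. By (3.5), $q\le1/T$. Put $\nu=|p|+|q|\lambda$ and $Y(w)=(p,q)\cdot(y'-w)/\nu$.

By convexity, $Y>0$ on $D_r$ and $rs/\nu\le Y(y)\le\lambda$. Along the process, $Y$ has bounded jumps, variance rate at least $|p|^2/\nu^2$, and drift $q/\nu\le C\lambda/(rs)$.

Let $M=\min(\sqrt j,c_0rs/\lambda)$, with $c_0$ small. We must bound the probability by $C\lambda/M$, so we may assume that $M/\lambda$ is large. This excludes $q/\nu\ge1/(2\lambda)$. Hence either $|p|/\nu\ge1/2$ or $q/\nu\le-1/(2\lambda)$. In both cases $Y(4M-Y)$ has drift at most $-1/8$ while $0<Y<M$.

The exit time $\zeta$ of $Y$ from $(0,M)$ therefore has $\mathbb E\zeta\le C\lambda M$. Optional stopping for $Y$ then gives $\mathbb P(Y_\zeta\ge M)\le C\lambda/M$. Finally $\mathbb P(\tau>j)\le\mathbb E\zeta/j+C\lambda/M\le C\lambda/M$. ∎

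## 4 Drifted iDLA

### 4.1 The model

Let $S^1,S^2,\dots$ be independent walks from $0$ that jump by $\xi$ at rate $1/\alpha$. Put $A(0)=\emptyset$. The set $A(i)$ is obtained by adding to $A(i-1)$ the first site of $S^i$ outside it. We write $A=A(n)$, and *eventually* means almost surely for all large $n$.

Standard exponential bounds show that, eventually,
$$A\subset\{t\ge-C_0\log n\},\qquad A\cap\{t\le R\}\subset\{|x|\le C_0\sqrt{R\log n}\}. \tag{4.1}$$
Let $G(y)=\int_0^\infty\mathbb P(S_j=y)\,dj$, so that $\mathcal KG=-\delta_0$.

**Lemma 4.1.** *We have $\int_J^\infty\mathbb P(S_j=y)\,dj\le C(1+J)^{-k/2}$ and $G(y)\le C(1+\|y\|)^{-k}$. For $t\ge1$,*
$$|G-\Phi|(y)\le Ct^{-1/2}(1+|x|^2/t)^{3/2}\Phi(y)+Ce^{-\|y\|^c}.$$

*Proof.* Put $w=y-(0,j)$ and $\gamma=\mathbb E\xi_t^2/\alpha$. We use the classical local estimates obtained by exponential tilting (see [15] and [12, §2.3]). First,
$$\mathbb P(S_j=y)\le C(1+j)^{-d/2}e^{-c\min(|w|^2/j,\,|w|)}.$$
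Second, for $j\ge1$ and $|w|\le j^{0.65}$,
$$\mathbb P(S_j=y)=\Phi(x,j)\frac{e^{-(t-j)^2/2\gamma j}}{\sqrt{2\pi\gamma j}}\big(1+O(j^{-1/2}+|w|^3j^{-2})\big).$$

Integrating the first estimate gives the first two claims. It also handles $|x|>t^{0.6}$ and the times $|j-t|>t^{0.6}$. In the remaining range, replace $j$ by $t$ in $\Phi$ and in the variance $\gamma j$. The relative error is $O\big((1+|w|^2/t)|j-t|/t\big)$, and integration in $j$ gives the last claim. ∎

### 4.2 The potential of the cluster

Define $U=G*(n\delta_0-\mathbf 1_A)$, so that $\mathcal KU=\mathbf 1_A-n\delta_0$.

**Lemma 4.2.** *Let $z\in\mathbb L$, and let $\pi\ge0$ be finitely supported, with*
$$h(y):=G(z-y)-\sum_{y'}\pi(y')G(y'-y)\ge0 .$$
*Put*
$$U^h=nh(0)-\sum_Ah=U(z)-\sum_{y'}\pi(y')U(y'),\qquad \sigma=\sum_{t(y)\ge-C_0\log n}h(y)^2 .$$
*For every $m$, outside an event of probability $2n^{-m}$, the following hold on the event (4.1), with $\mathcal N=C_m(\sqrt{\sigma\log n}+\log n)$:*
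$$z\notin A\ \Rightarrow\ U^h\le\mathcal N,\qquad\quad A\cap\operatorname{supp}\pi=\emptyset\ \Rightarrow\ U^h\ge-\mathcal N.$$

*Proof.* Let $0<\vartheta\le1/(2G(0))$. The function $1-\vartheta h\ge\frac12$ is superharmonic for $S$ away from $z$. If $z\notin A$, no walker visits $z$ up to the time it settles. Optional stopping, one walker at a time, gives
$$\mathbb E\Big[\prod_{y\in A}(1-\vartheta h(y));\ z\notin A\Big]\le e^{-\vartheta nh(0)}.$$
By Markov's inequality, $z\notin A$ implies $\vartheta U^h\le\vartheta^2\sigma+m\log n$ outside an event of probability $n^{-m}$. Now optimise $\vartheta$. For the second claim use $1+\vartheta h$, which is superharmonic away from $\operatorname{supp}\pi$. ∎

We apply the lemma to polynomially many functions $h$, so its conclusions hold eventually for all of them. Each is the expected occupation measure of $Z$, started at $z$ and killed at some stopping time.

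Let $p(j)$ be the probability of not being killed by time $j$. Consider the part of $h$ coming from times in $[J,2J]$. By the Markov property at time $J/2$, it is dominated by a mixture, of total weight $p(J/2)$, of functions with sum $J$ and maximum at most $CJ^{-1/2}$. Times beyond $C(t(z)^++\log n)$ contribute $O(1)$. Summing over dyadic $J$,
$$\sqrt\sigma\le C+C\sum_{1\le J\le C(t(z)^++\log n)}p(J/2)\,J^{1/4}. \tag{4.2}$$

Take first $\pi=0$, and put $\mathcal N(t)=C(t^+)^{1/4}\sqrt{\log n}+C\log n$. Eventually, for all sites with $|y|\le n^2$,
$$U(y)\ge-\mathcal N(t),\qquad\text{and}\qquad U(y)\le\mathcal N(t)\ \text{ if }y\notin A. \tag{4.3}$$

**Proposition 4.3.** *Let $H=G*(\mathbf 1_{D_R}-\mathbf 1_A)$ and $E(t)=\sqrt t\,L(R,t)^{3/2}$. Eventually, at all sites with $|y|\le n^2$ and $t\ge R/8$,*
$$|H|\le CE(t),\qquad |U-u_R|\le CE(t)(1+u_R/t).$$

*Proof.* We first claim that $|G*\mathbf 1_{D_R}-v_R|\le C\sqrt t$ for $t\ge1$. Split the convolutions according to the time increment. Increments at most $C$ contribute $O(1)$. For increments of order $\ell^2$, with $\ell\le\sqrt t$ dyadic, Lemma 4.1 shows that replacing $G$ by $\Phi$ costs $O(\ell)$.

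Replacing the sum by an integral also costs $O(\ell)$. On lattice cells inside $D_R$, this follows from the derivative bounds for $\Phi$. The boundary of the convex set $D_R$ meets $O(\ell^{k+1})$ cells in any box of dimensions $\ell^k\times\ell^2$. There $\Phi=O(\ell^{-k})$, with Gaussian decay from box to box. The claim follows.

Next, $(1+|x|^2/t)^{3/2}n\Phi\le CL^{3/2}(n\Phi+t)$ and $n\Phi\le u_R+t$. So $F=U-H=nG-G*\mathbf 1_{D_R}$ satisfies
$$|F-u_R|\le CE(t)(1+u_R/t)\qquad(t\ge R^{1/4}).$$
In this range $CE(t)\le t$. Hence $F\ge-CE$ throughout it, and $F\le CE$ outside $D_R$. Note that $E$ is increasing.

Start $Z$ at $y$, and stop it when it leaves $A$ or when its time coordinate leaves $[R^{1/4},2t]$. Until then $\mathcal KH=\mathbf 1_A-\mathbf 1_{D_R}\ge0$. There are three ways to stop:

- At a vacant site, $H=U-F\le CE(t)$ by (4.3).
- Below time $R^{1/4}$, $|H|\le CR^{1/4}$ by (4.1).
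- Above time $2t$, $|H|\le Ct$, and this has probability at most $e^{-ct}$.

Thus $H(y)\le CE(t)$. For the lower bound, stop on leaving $D_R$ instead of $A$. Then $\mathcal KH\le0$ until stopping, and $H=U-F\ge-CE(t)$ outside $D_R$. ∎

### 4.3 A local estimate

Fix $t_*\in[R/2,2TR^2]$, and put
$$\Sigma=\{t_*/2\le t\le2t_*\},\qquad L=L(R,t_*),\qquad \Lambda=LR/\sqrt{t_*},\qquad \omega(t)=R^2/t,\qquad\omega_*=\omega(t_*).$$
Since $\omega_*\ge c$, we have $L^4\Lambda\le C\omega_*^{2/3}$ and $L^4\omega_*^{2/3}\le C\omega_*^{7/8}$.

Define $e(s)=1$ for $|s|\le C\Lambda$, $\ e(s)=(R/(t_*|s|))^{1/2}$ for $C\Lambda<|s|\le3R$, and $e(s)=0$ otherwise. This function is even and unimodal, and $\int e\le C\Lambda$.

**Lemma 4.4.** *For $r\le3R$, on $\Sigma$,*
$$|\mathcal Ku_r-\mathbf 1_{D_r}|\le CL^2t_*^{-3/2}(u_r+t_*)+CL\,e(r-\rho).$$

*Proof.* Within distance $C$ of $\partial D_r$, Lemma 3.3(i) gives $u_r\le Ct_*$ and $|r-\rho|\le C\Lambda$. Lemma 3.1(iii) then gives $|\mathcal Ku_r|\le CL$. Farther outside $D_r$, the left side is zero.

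Farther inside, Taylor's formula bounds it by the nearby values of $|\nabla^3u_r|+|\nabla\partial_tu_r|+|\partial_t^2u_r|$. Put $f=u_r'/|x|$. Then
$$|\nabla^3u_r|\le C(|u_r'''|+|f'|),\qquad u_r'''=2\partial_tu_r'-(k-1)f'.$$
The function $\partial_tu_r$ is caloric, and $f$ is a radial caloric function in space dimension $k+2$. Both are bounded by $CLg_r/t_*$. Interior estimates on a ball of radius $\ell\ge C$ inside $D_r$ therefore bound the error by $CL\sup g_r/(t_*\ell)$.

If $\lambda\ge c\sqrt{t_*}/L$, take $\ell$ of order $\sqrt{t_*}/L$. Lemma 3.3(i) gives the first term.

Otherwise take $\ell=\lambda/2$. On this ball $r-\rho\le r/2Q$, and the quantities $s,\lambda$ vary by bounded factors. By (3.3), Lemma 3.4 and $\lambda^2\le Crs$,
$$\sup g_r/(t_*\ell)\le C\big(t_*^{-1/2}+(rs)^{-1/2}\big).$$
Finally $rs\ge c$ and $t_*\le Cr^2$, so $(rs)^{-1/2}\le Ce(s)$. ∎

Now let $r_1\in[R,2R]$, and let $z$ be a site with
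$$|t(z)-t_*|\le t_*/10,\qquad \omega_*^{2/3}\sqrt{\log n}\le s:=r_1-\rho(z)\le R^{0.9}. \tag{4.4}$$
Put $\lambda=\operatorname{dist}(z,D_{r_1}^c)$ and $V=\lambda^2/s$. By Lemma 3.3,
$$\lambda\ge cs/\Lambda\ge c\sqrt{\log n},\qquad\lambda^2=o(t_*).$$

Start $Z$ at $z$, and let $\theta$ be its exit time from $D_{r_1}\cap\Sigma$. Call the exit *free* if $Z_\theta\notin\Sigma$. Except with probability $e^{-ct_*}$, a free exit takes time at least $t_*/8$. Also, $\theta$ has an exponential tail beyond $2t_*$. Lemma 3.4 thus gives
$$\mathbb E\theta\le CLRV,\qquad \mathbb P(\text{free})\le C\big(\lambda/\sqrt{t_*}+V/R\big)\le CLRV/t_*. \tag{4.5}$$

Kill $Z$ at time $\theta$ if the exit is not free, and let it run forever otherwise. Its expected occupation measure $h$ has the form required in Lemma 4.2, with $\pi$ supported in $\Sigma\setminus D_{r_1}$.

**Lemma 4.5.** *We have $\mathbb E\,u_R(Z_\theta)\le CL^2RV$ and, for every $r\le r_1$,*
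$$\mathbb E\int_0^\theta|\mathcal Ku_r-\mathbf 1_{D_r}|(Z_j)\,dj\le CL^4\Lambda V.$$

*Proof.* Let $a=C_1L\Lambda$, with $C_1$ large, and $r_2=r_1+4a$. For large $n$ we have $4a\le s$. By (3.3) and Lemmas 3.3(ii) and 3.4,
$$g_{r_2}(z)\le CLRV. \tag{4.6}$$

Put $f=(t/t_*)u_{r_2}$. In $D_{r_1}\cap\Sigma$, Lemmas 4.4 and 3.3(i) give
$$\mathcal Kf(y)=\frac t{t_*}\mathcal Ku_{r_2}(y)-\frac{\mathbb E[\xi_tu_{r_2}(y-\xi)]}{\alpha t_*}\le CL-\frac{u_{r_2}(y)}{2t_*}.$$
Dynkin's formula, (4.5) and (4.6) yield
$$\mathbb E\,u_{r_2}(Z_\theta)+\frac1{t_*}\mathbb E\int_0^\theta(u_{r_2}+t_*)(Z_j)\,dj\le CL^2RV.$$
This proves the first claim. It also shows that, for $r\le r_2$, the first term in Lemma 4.4 contributes at most $CL^3\Lambda V$.

For the second term, let $\mu$ be the expected occupation measure of $\rho(Z_j)$ up to time $\theta$, and let $M=\sup_r\mu[r,r+a]<\infty$. Write $\bar u_r=a^{-1}\int_r^{r+a}u_{r'}\,dr'$. For $r\le r_1$, convexity in the radius gives
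$$w:=(\bar u_{r_1+3a}-\bar u_{r_1+a})-(\bar u_{r+a}-\bar u_{r-a})\ge0 .$$
Moreover $w(z)\le2aQg_{r_2}(z)/r_2\le CaLV$, by (3.2) and (4.6).

In $D_{r_1}\cap\Sigma$ we have $\mathcal Kw\le-\mathbf 1_{[r,r+a]}(\rho)$, up to the averaged errors of Lemma 4.4. By Fubini's theorem, an average of $e(r'-\rho)$ over an interval of length $a$ has $\mu$-integral at most $(M/a)\int e$. Dynkin's formula and $w\ge0$ now give
$$M\le CaLV+CL^3\Lambda V+CL\Lambda M/a.$$
For large $C_1$, the last term is at most $M/2$. Hence $M\le CL^3\Lambda V$. Since $e$ is unimodal, $\int e(r-\rho)\,\mu(d\rho)\le CM$ for every $r$, and the lemma follows. ∎

**Proposition 4.6.** *For $0<r\le R$, put*
$$I=u_r(z)+\mathbb E_z\int_0^\theta(\mathbf 1_{D_r}-\mathbf 1_A)(Z_j)\,dj,\qquad \mathcal E=C\lambda\sqrt{\log n}+C\big(\omega_*^{2/3}+L^2(R-r)\big)\frac{\lambda^2}s,$$
*where the expectation is over $Z$ only. Eventually, the following hold whenever (4.4) holds, $r_1\in\{R\}\cup\mathbb N$, and $t_*$ is the time coordinate of a site with $|y|\le n^2$:*

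(a) *if $z\notin A$, then $I\le\mathcal E$;*

(b) *if $A\cap\Sigma\subset D_{r_1}$, then $I\ge-\mathcal E$.*

*Proof.* Dynkin's formula for $U$ gives $U^h=\mathbb E[U(Z_\theta);\text{free}]-\mathbb E\int_0^\theta\mathbf 1_A(Z_j)\,dj$. Subtract the formula for $u_r$, which vanishes at exits that are not free:
$$U^h-I=\mathbb E[(U-u_r)(Z_\theta);\text{free}]+\mathbb E\int_0^\theta(\mathcal Ku_r-\mathbf 1_{D_r})(Z_j)\,dj.$$
By Proposition 4.3, (3.2) and convexity in $r$, at a free exit
$$|U-u_r|\le C\big(L^{3/2}t_*^{-1/2}+(R-r)/R\big)(u_R+t_*).$$
Lemma 4.5 and (4.5) therefore give $|U^h-I|\le C(L^4\Lambda+L^2(R-r))V$.

By Lemma 3.4 and (4.5), $p(j)\le C\min(1,\lambda/\sqrt j+V/R)$ for $j\le Ct_*$. Hence (4.2) gives
$$\sqrt\sigma\le C\sqrt\lambda+C\min(1,V/R)\sqrt R\le C\sqrt\lambda+C\sqrt V\le C\lambda.$$
Lemma 4.2 completes the proof. ∎

### 4.4 Thin tentacles

The next lemma is a parabolic version of [8, Lemma A]. Its proof uses a crossing estimate in the manner of [2].

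**Lemma 4.7.** *Eventually, for all $z_0\in A$ and $C\sqrt{\log n}\le\lambda<\|z_0\|/2$, there is a site $z\in B=B(z_0,2\lambda)$ with*
$$\mathbb E_z\int_0^{\theta_B}\mathbf 1_A(Z_j)\,dj\ge c\lambda^2,$$
*where $\theta_B$ is the exit time from $B$.*

*Proof.* We show that, for a small constant $\beta$ and large $\lambda$,
$$\mathbb P\big(z_0\in A,\ |A\cap B(z_0,\lambda)|\le\beta\lambda^Q\big)\le Ce^{-c\lambda^2}. \tag{4.7}$$
This suffices, by a union bound over $z_0$ and integer $\lambda$. Indeed, by time reversal, each site of $A\cap B(z_0,\lambda)$ contributes at least $c\lambda^2$ to the sum of the expectations over $z\in B$.

By Lemma 4.1, a walk spends expected time at most $CN^{2/Q}$ in any set of $N$ sites. By Markov's and Doob's inequalities, it therefore leaves that set before moving a distance $CN^{1/Q}$ with probability at least $1/2$.

Let $N(a)$ count the walkers that reach $B(z_0,a)$ no later than they settle. Let $N_0\in[4\beta\lambda^Q,8\beta\lambda^Q)$ be a power of two. While $|A(i)\cap B(z_0,\lambda)|\le\beta\lambda^Q$, a walker entering $B(z_0,\lambda/2)$ settles in $B(z_0,\lambda)$ with conditional probability at least $1/2$. So on the event in (4.7) we have $N(\lambda/2)\le N_0$, except with probability $e^{-cN_0}$.

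If $z_0\in A$, the path of its walker contains at least $c_1\lambda$ sites of $A\cap B(z_0,\lambda/4)$. Thus $N(\lambda/4)\ge c_1\lambda$.

For each power of two $N\in[c_1\lambda,N_0]$, set
$$m=\lceil4+\epsilon\lambda^2/N\rceil,\qquad w_N=C_2\,m\,(N/m)^{1/Q}.$$
For small $\epsilon$ we have $N\ge m$. Divide the shell between radii $a-w_N$ and $a$ into $m$ shells of equal width. When one of the first $N$ walkers reaches $B(z_0,a)$, at least half of these shells hold at most $2N/m$ occupied sites. For large $C_2$, the walker therefore crosses all of them with conditional probability at most $2^{-m/2}$. Hence
$$\mathbb P\big(N(a)\le N,\ N(a-w_N)>N/2\big)\le2^{N-mN/4}\le2^{-\epsilon\lambda^2/4}.$$
Since $Q>2$,
$$\sum_Nw_N\le C\big(\beta^{1/Q}+\epsilon^{1-1/Q}c_1^{2/Q-1}\big)\lambda\le\lambda/4$$
for small $\beta$ and $\epsilon$. Halving $N$ successively gives $N(\lambda/4)<c_1\lambda$, except with probability $Ce^{-c\lambda^2}$. This proves (4.7). ∎

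### 4.5 Limiting shape

**Theorem 4.8** (Internal bound). *There is $K$ such that, eventually, $A$ contains every site with $t\ge R/2$ and $\rho\le R-K\omega(t)^{2/3}\sqrt{\log n}$.*

*Proof.* Let $z$ be such a site. The clusters increase, so we may replace $n$ by the smallest integer for which the inequality on $\rho(z)$ holds. This integer is still large, since $\rho(z)^2\ge t(z)/T$.

Take $t_*=t(z)$ and $r=r_1=R$. By minimality, $s/(K\omega_*^{2/3}\sqrt{\log n})\in[1,2]$, so (4.4) holds. Then $\lambda\ge cK\sqrt{\log n}$ and $\mathcal E\le C\lambda^2/K$. On the other hand, $I\ge u_R(z)\ge c\lambda^2$ by Lemma 3.3(iii). For large $K$, Proposition 4.6(a) forces $z\in A$. ∎

**Theorem 4.9** (External bound). *There is $K'$ such that, eventually, every site of $A$ with $t\ge R$ satisfies $t\le2TR^2$ and $\rho\le R+K'\omega(t)^{7/8}\sqrt{\log n}$.*

*Proof.* We begin with a crude bound. Let $z_0\in A$ have time coordinate $t\ge R$, and put $\lambda=t^{0.26}$. If $B(z_0,3\lambda)$ missed $D_R$, Proposition 4.3 would give $|U|\le CE(t)=o(\lambda^2)$ there. By Dynkin's formula, this contradicts Lemma 4.7. Hence $t\le2TR^2$ and, by Lemma 3.3(i), $\rho(z_0)\le R+R^{0.8}$.

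Let $\kappa$ be the maximum of $(\rho-R)/\omega^{7/8}$ over $A\cap\{t\ge R\}$, attained at $z_0$. Suppose that $\kappa\ge K'\sqrt{\log n}$. The crude bound shows that $t_*:=t(z_0)\ge2R$ and that $s_0:=\rho(z_0)-R=\kappa\omega_*^{7/8}$ is at most $R^{0.8}$.

Choose an integer $r_1\in[R+2s_0,R+3s_0]$, and put $r=R-K\omega(t_*/2)^{2/3}\sqrt{\log n}$. By Theorem 4.8 and the maximality of $\kappa$,
$$D_r\cap\Sigma\cap\mathbb L\subset A\cap\Sigma\subset D_{r_1}.$$

Let $\lambda_0=\operatorname{dist}(z_0,D_{r_1}^c)$, so that $\lambda_0\ge c\kappa$, and let $B=B(z_0,\lambda_0/10)$. By Lemma 3.3(ii) and (iii), $B\subset(D_{r_1}\cap\Sigma)\setminus D_R$. Moreover every site $z\in B$ satisfies (4.4), with $s\asymp s_0$ and $\lambda\asymp\lambda_0$. Since $u_r(z)=0$, Proposition 4.6(b) gives
$$\mathbb E_z\int_0^{\theta_B}\mathbf 1_A(Z_j)\,dj\le-I\le\mathcal E\le CK\lambda_0^2\,\frac{\sqrt{\log n}}\kappa\le\frac{CK}{K'}\lambda_0^2 .$$
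For large $K'$, this contradicts Lemma 4.7. ∎

We now deduce the upper bounds in Theorem 1.1. Let $y$ be a site in $A\,\triangle\,D_R$, and write $\phi_n(y)=(\hat x,\tau)$.

Suppose first that $t(y)\ge R$. The two theorems give
$$|\rho(\hat x,\tau)-1|\le\epsilon:=C\tau^{-7/8}\sqrt{\log n}/R=o(1).$$
If $\tau$ exceeds a small constant, a parabolic dilation moves the point to $\partial D$ by a Euclidean distance at most $C\epsilon$, which suffices.

For small $\tau$, put $\tau'=\tau/\rho(\hat x,\tau)^2$. By (3.4), $\big||\hat x|^2-b(\tau')\big|\le C\epsilon\tau\log(1/\tau)$. Concavity and (3.4) give $b'\ge1$ near $0$. So a time shift of at most $C\epsilon\tau\log(1/\tau)\le C\sqrt{\log n}/R$ reaches $\partial D$.

Suppose next that $t(y)<R$. A point of $D$ with $\tau<1/R$ is within $1/R$ of $D^c$. For $y\in A$, (4.1) and (3.4) show that $(\hat x,C/R)\in D$ for a large constant $C$.

Thus $\delta_I,\delta_O\le C\sqrt{\log n}/R$. Since $D$ is convex, the Hausdorff distance lies between $\delta_O$ and $\delta_O+C(\delta_I+1/R)$.

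## 5 Properties of the cluster

It remains to prove the lower bounds. In this section, put $\ell=\sqrt{\log n}$ and $t_*=TR^2/4$. For a small constant $a\in(0,1)$, let
$$n_0=\lfloor(R-a\ell)^Q\rfloor,\qquad A_0=A(n_0),$$
so that $n-n_0\asymp a\ell R^d$. No constant below depends on $a$. By Theorems 4.8 and 4.9, for a large constant $K_1$, eventually
$$D_{R-K_1\ell}\cap\Sigma\cap\mathbb L\subset A_0\cap\Sigma\subset A\cap\Sigma\subset D_{R+K_1\ell}. \tag{5.1}$$

The function $b$ is positive and locally Lipschitz on $(0,T)$. With Lemma 3.3(i), this gives $\partial\rho/\partial|x|\asymp1$ and $|\partial_t\rho|\le C/R$ near $\partial D_R\cap\Sigma$.

Fix a possible step $\xi^0$ with $\xi_x^0\ne0$. Let $\chi_0\ge0$ be a smooth bump with small support, equal to $1$ near the point of $\partial D$ at time $T/4$ in the direction $\xi_x^0$. Put $\chi=\chi_0\circ\phi_n$. On its support, a step $\xi^0$ increases $\rho$ by an amount of order $1$.

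Proposition 4.3, applied at time $n_0$, gives $|H|\le CR$ near this support. The adjoint of $\mathcal K$ applied to $\chi$ is $O(R^{-2})$. Summation by parts therefore gives, eventually,
$$\Big|\sum_{\mathbb L}\chi\,\big(\mathbf 1_{A_0}-\mathbf 1_{D_{R-a\ell}}\big)\Big|\le CR^d. \tag{5.2}$$
Note also that a shell $\{r\le\rho<r+j\}$ near $\partial D_R$, with $j\ge C$, has total $\chi$-weight of order $jR^d$.

### 5.1 Holes

**Lemma 5.1.** *For small $a$, eventually some site of $\operatorname{supp}\chi$ with $\rho<R-a\ell/2$ is not in $A$.*

*Proof.* Condition on $A_0$. By (5.2), at least $R^d$ such sites are missing from $A_0$, and by (5.1) they have $\rho\ge R-K_1\ell$. Select $\lfloor R^{1/4}\rfloor$ of them at mutual distances at least $R^{1/2}$. By Lemma 4.1, a walk started at one of them hits another with probability at most $1/2$.

Take $r_1=R+K_1\ell$, and stop the remaining walks when they enter $\Sigma\setminus D_{r_1}$. By (5.1), it suffices to find a selected site that none of the stopped walks visits.

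For a selected site $z$ we have $s\asymp\ell$ and $\lambda\le C\ell$. The function $h$ of Section 4.3 is superharmonic for $S$ off $\Sigma\setminus D_{r_1}$, and $h(z)\ge\alpha$. By (4.5), a stopped walk hits $z$ with probability at most
$$Ch(0)=C\,\mathbb E_z[G(Z_\theta);\text{free}]\le C\ell R^{-d}=:p.$$

Let $N_j$ be the number of selected sites still unvisited after $j$ walks. The next walk visits at least $i$ of them with conditional probability at most $N_jp\,2^{1-i}$. With $\gamma=12Q$ and $1\le i\le N$,
$$\Big(\frac{1+N}{1+N-i}\Big)^\gamma\le1+\frac{Ci^{2\gamma}}{1+N}.$$
Each walk therefore multiplies $\mathbb E(1+N_j)^{-\gamma}$ by at most $1+Cp$. Hence
$$\mathbb P(N_{n-n_0}=0\mid A_0)\le R^{-\gamma/4}e^{Cp(n-n_0)}\le n^{-3+Ca}.$$
This is summable for small $a$. ∎

### 5.2 Tentacles

**Lemma 5.2.** *For small $a$, eventually $A$ contains a site of $\operatorname{supp}\chi$ with $\rho\ge R+a\ell$.*

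*Proof.* Condition on $A_0$, and suppose it contains no such site. By (5.2), the sites of $D_{R+a\ell}\setminus A_0$ have total $\chi$-weight at most $Ca\ell R^d$.

In $\{\chi=1\}$ there are at least $cR^d$ disjoint segments $y,y+\xi^0,y+2\xi^0,\dots$ that begin at their first site with $\rho\ge R-2K_1\ell$ and end at their first site with $\rho\ge R+a\ell$. Each has length at most $C\ell$. At least half of them contain at most $m=\lceil Ca\ell\rceil$ vacant sites. We keep only these.

We claim that a walk from $0$ reaches the first site $y$ of a given segment, before leaving $A_0$, with probability at least $cR^{-d}$. Let $r=R-K_1\ell$, and let $\theta$ be the exit time of $Z$ from $D_r\cap\Sigma$, starting from $y$.

The function $\varphi=r^2b(t/r^2)-|x|^2$ satisfies $\varphi(y)\ge cR$ and $\mathcal K\varphi\ge-C$ on $\Sigma$. It is at most $CR^2$ at a free exit, and nonpositive at any other exit. A free exit requires $cR^2$ jumps, so it has probability at most $C\,\mathbb E\theta/R^2$. Dynkin's formula gives $\mathbb E\theta\ge cR$.

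Let $\tau\ge\theta$ be the exit time of $Z$ from $A_0$. Let $G_0(y)$ be the expected time that $S$ spends at $y$ before leaving $A_0$. Write $U_0$ for the potential of $A_0$. Time reversal, Dynkin's formula and (4.3) give
$$n_0G_0(y)=\mathbb E_y\tau+U_0(y)-\mathbb E_yU_0(Z_\tau)\ge cR-C\sqrt{R\log n}.$$
Dividing by $n_0G(0)$ proves the claim.

So a walk reaches $y$ inside $A_0$, and then follows the segment to its end, with probability at least $cR^{-d}e^{-C\ell}$. These events are disjoint for different segments, because the first site outside $A_0$ identifies the segment. If $m$ of the last $n-n_0$ walks follow the same segment, they fill it.

For a given segment, the binomial formula shows that this has probability at least $\frac12(ce^{-C\ell})^m\ge n^{-Ca}$. Multinomial counts are negatively associated [16]. Hence the probability that no segment is filled is at most $\exp(-cR^dn^{-Ca})$, which is summable for small $a$. ∎

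Since $\rho$ is locally Lipschitz, Lemmas 5.1 and 5.2 give $\delta_I,\delta_O\ge c\sqrt{\log n}/R$ eventually.

## 6 Conclusion

Section 3 established points 2 and 3 of Theorem 1.1. Sections 4 and 5 gave the upper and lower bounds of point 1, so the theorem is proved. The order of the fluctuations is the same in every dimension $d\ge2$. We have not determined whether the normalised errors converge to constants, and walks with unbounded steps are not covered.
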